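\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}\newcommand{\CC}{\mathcal C}\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}\newcommand{\G}{\mathcal G}\newcommand{\K}{\mathcal K}
\newcommand{\TT}{\mathcal T}\newcommand{\eps}{\varepsilon}\newcommand{\ind}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Ergodicity near the 2-$d$ NLS]{On the ergodic hypothesis near the two-dimensional nonlinear Schr\"odinger equation}
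\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ergodicity of Gibbs measures for small perturbations of the Wick ordered defocusing nonlinear Schr\"odinger equation (NLS) on $\T^2$. In a space of smooth interactions containing that of NLS, we show that the Gibbs measure of a generic Hamiltonian is weakly mixing for the deterministic flow. Among gauge and translation invariant Hamiltonians, the renormalized mass is generically the only measurable conserved quantity. We also show that NLS itself becomes mixing when a Ginzburg-Landau thermostat, driven by one real Brownian motion, acts on its spatial mean. Time averages then converge to Gibbs averages uniformly in the inviscid limit. Both results fail for finite-dimensional truncations.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Gibbs measures and the ergodic hypothesis}
Equip $\T^2=(\R/2\pi\Z)^2$ with the normalized Lebesgue measure. We identify a distribution $u$ with its Fourier coefficients $(u_n)$, and write $u_{\le N}$ for its projection onto the space $E_N$ of modes $|n|\le N$. Set $\omega_n=1+|n|^2$ and $H_0=\sum\omega_n|u_n|^2$. The Gaussian free field $\mu$ is the measure under which the $\omega_n^{1/2}u_n$ are independent standard complex Gaussians. With a real interaction $R$ we associate the equation and the Gibbs measure
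\begin{equation}\label{eq}
i\partial_tu=(1-\Delta)u+\partial_{\bar u}R(u),\qquad d\rho_R=Z^{-1}e^{-R}d\mu .
\end{equation}
Let $W^N_{p,q}=\int:\!u_{\le N}^p\bar u_{\le N}^q\!:dx$, and let $W_{p,q}$ be its limit in $L^2(\mu)$. Fix $m\ge2$, and put $V_N=\frac1mW^N_{m,m}$ and $V=\frac1mW_{m,m}$. By Nelson's estimate,
\begin{equation}\label{nelson}
V_N\to V\quad\text{and}\quad e^{-V_N}\to e^{-V}\quad\text{in $L^p(\mu)$ for all $p<\infty$;}
\end{equation}
see \cite[Propositions 1.1 and 1.2]{OT}. For $R=V$, \eqref{eq} is the Wick ordered NLS with nonlinearity $:\!|u|^{2m-2}u\!:$, and we write $\rho=\rho_V$.

Let us review what is known. The statistical mechanics of NLS goes back to Lebowitz, Rose, and Speer \cite{LRS}. The invariance of $\rho$ is due to Bourgain \cite{B} for $m=2$, and to Deng, Nahmod, and Yue \cite{DNY} in general. Zine \cite{Z} obtained the cubic dynamics as the inviscid limit of the stochastic complex Ginzburg-Landau equation (SCGL) at equilibrium, on bounded time intervals. These results do not say whether time averages are given by the Gibbs measure. This is the ergodic hypothesis, on which the statistical interpretation of $\rho$ rests.

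For the Hamiltonian flow, this question is open. Relaxation is known when a heat bath acts on all the modes \cite{LMW,CFL}. It is also known for degenerate noise, when the dissipation acts on infinitely many modes; see for instance \cite{HM,DO,KNS,CXZ}. For a wave equation with finite rank dissipation, ergodicity was obtained under an ultraviolet cutoff \cite{RT,WT}. In finite dimensions, KAM theory obstructs even the generic version of the hypothesis: a generic smooth Hamiltonian is not ergodic on its energy surfaces, by Markus and Meyer \cite{MM}.

We show that this obstruction disappears for fields.

\begin{theorem}[formal version]
A generic smooth Hamiltonian perturbation of NLS satisfies the ergodic hypothesis. So does NLS itself, once its spatial mean is coupled to an arbitrarily weak heat bath.
\end{theorem}

\subsection{Rigorous statement of the main results}
A function of finitely many modes is called \emph{cylindrical}. A function is \emph{symmetric} if it is invariant under all the maps $u\mapsto e^{i\theta}u(\cdot+y)$. We treat two cases at once. In the \emph{general case}, $\CC$ is the space of real smooth cylindrical functions that are bounded together with all their derivatives. In the \emph{symmetric case}, $\CC$ consists of the symmetric functions of this kind.

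\begin{definition}
A complete metric space $\X$ of real random variables, containing $\CC$ as a dense subset, is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] $R$, $e^{-R}$, and each partial derivative of $R$ of order at most two depend continuously on $R\in\X$ in $L^p(\mu)$, for all $p<\infty$.
\item[(A2)] For every $R'\in\CC$ and every neighborhood $\U$ of $R'$, there is $k$ with the following property. Given a finite set of modes, $R'+h\in\U$ for all $h\in\CC$ that depend on these modes only and have small enough $C^k$ norm.
\end{itemize}
\end{definition}

The main example is the completion $\X_{\rm S}$ of $\CC$ for the distances
\[
\|R-R'\|_{\mathbb D^{k,p}}+\|e^{-R}-e^{-R'}\|_{L^p(\mu)},\qquad k,p\in\mathbb N,
\]
where $\mathbb D^{k,p}$ is the Sobolev space of order $k$ over $\mu$. In both cases, $\X_{\rm S}$ contains $V$. Indeed, a smooth cutoff in $\|u_{\le N}\|_{L^2}^2$ shows that $V_N\in\X_{\rm S}$. Moreover, $V_N\to V$ by \eqref{nelson}, since all the Sobolev norms are equivalent on a fixed Wiener chaos.

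An \emph{equilibrium solution} of \eqref{eq} is a process $u$ such that $u(t)$ has law $\rho_R$ for every $t$, and whose Fourier coefficients are continuous and solve the time-integrated equation. Let $M=W_{1,1}$ be the renormalized mass.

\begin{theorem}[generic ergodicity]\label{T1}
Let $\X$ be admissible. For all $R$ in a residual subset of $\X$, the following hold.

\textup{(i)} Equation \eqref{eq} has a global flow $\Phi^R_t$ preserving $\rho_R$. Every equilibrium solution is almost surely given by $\Phi^R_t(u(0))$.

\textup{(ii)} In the general case, $\Phi^R$ is weakly mixing.

\textup{(iii)} In the symmetric case, every measurable conserved quantity is a function of $M$. Thus, for every $\psi\in L^1(\rho_R)$,
\[
\frac1T\int_0^T\psi(\Phi^R_tu)\,dt\longrightarrow\E_{\rho_R}[\psi\,|\,M]\qquad\text{almost surely.}
\]
\end{theorem}

In particular, NLS is a limit in $\X_{\rm S}$ of deterministic autonomous Hamiltonian equations which have the same symmetries and are ergodic at fixed mass.

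Our second result leaves the nonlinearity unchanged. Let $F_N(u)=(1-\Delta)u+\partial_{\bar u}V_N(u)$, and let $\beta$ be one real Brownian motion. For $\gamma>0$, consider
\begin{equation}\label{scgl}
du=-iF_N(u)\,dt-\gamma\Big(\Re\int F_N(u)\,dx\Big)dt+\sqrt\gamma\,d\beta .
\end{equation}
This is the truncated SCGL, with friction and noise projected onto the real constants. It preserves $\rho_{V_N}$, and we denote by $u^{\gamma,N}$ its stationary solution. As in \cite{OT}, these processes are tight as $N\to\infty$. We call any limit point in law a \emph{stationary solution with viscosity $\gamma$}.

\begin{theorem}[one thermostatted coordinate]\label{T2}
Let $m\ge2$.

\textup{(i) (mixing)} Let $u$ be a stationary solution with viscosity $\gamma>0$. For all $\varphi,\psi\in L^2(\rho)$,
\[
\lim_{t\to\infty}\E[\varphi(u(0))\psi(u(t))]=\int\varphi\,d\rho\int\psi\,d\rho .
\]

\textup{(ii) (inviscid limit)} Let $N_k\to\infty$, $0<\gamma_k\le1$, and $\gamma_kT_k\to\infty$. For every bounded continuous cylindrical $\psi$,
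\[
\frac1{T_k}\int_0^{T_k}\psi(u^{\gamma_k,N_k}(t))\,dt\longrightarrow\int\psi\,d\rho\qquad\text{in mean square.}
\]
\end{theorem}

For finite $N$, \eqref{scgl} is not ergodic, because it conserves the momentum $P_N=\sum_{|n|\le N}n|u_n|^2$. This obstruction disappears in the limit because the variance of $P_N$ diverges.

\subsection{Outline of the proof}
For Theorem \ref{T1}, semicontinuity shows that the invariant sets of a generic Hamiltonian survive, approximately, all small perturbations (Section \ref{S3}). We then build a perturbation that destroys every invariant set not allowed by the symmetries (Section \ref{S4}). Given $k$, we use $O(k)$ modes as a clock, which visits $q^{2k+2}$ disjoint cells of size $1/q$. In each cell, it delivers a kick of size about $q^{-k-1}$ with an independent sign. The perturbation is small in $C^k$, while the kicks add up to a diffusion of unit size. The dimension of the clock grows with $k$, which is how infinite dimensionality defeats KAM theory.

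Theorem \ref{T2} reduces to a rigidity property of NLS: a conserved quantity that does not depend on $\Re u_0$ is constant (Section \ref{S5}). The usual saturation argument produces no new mode here, and the required Poisson brackets of Wick powers diverge. We average them over a short time and subtract the divergent terms. This shows that the conserved quantity is invariant under the \emph{linear} flow, and the problem becomes finite-dimensional.

\subsection{Further remarks}
\begin{remark}
We do not prove that NLS itself is ergodic at fixed mass, since $V$ need not lie in the residual set. The perturbations in Theorem \ref{T1} are nonlocal, and those in $\X_{\rm S}$ may be as rough as $V$. Theorem \ref{T2} gives no rate of mixing. It holds for every limit point, and we make no uniqueness claim there.
\end{remark}

\begin{remark}
The completion of $\CC$ in $C_b^\infty(H^{-1}(\T^2))$ is also admissible. In this space, \eqref{eq} is a smooth, globally Lipschitz perturbation of the linear Schr\"odinger equation. Hence, the generic perturbation of this kind is weakly mixing.
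\end{remark}

\begin{remark}
Generic ergodicity by Baire category goes back to Oxtoby and Ulam \cite{OU}, in the $C^0$ topology. Katok \cite{K} constructed smooth ergodic perturbations of degenerate integrable systems. The use of continuity points is familiar from work of Ma\~n\'e and Bochi \cite{Bo}, and generic uniqueness for differential equations is an idea of Orlicz. Deducing ergodicity from the interplay between a noise and a Hamiltonian flow follows \cite{FFL}. Identity \eqref{kms} below is a form of the classical KMS condition \cite{GV}.
\end{remark}

\section{Notations and a basic lemma}
We use the Poisson bracket
\[
\{A,B\}=-i\sum_n\big(\partial_{u_n}A\,\partial_{\bar u_n}B-\partial_{\bar u_n}A\,\partial_{u_n}B\big),
\]
so that $\dot A=\{A,H\}$ along the flow of $H$. Polynomials are always cylindrical. We set $M_N=W^N_{1,1}$ and $f_N=\E_\mu[f\,|\,u_{\le N}]$.

\begin{lemma}\label{L0}
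Let $f\in L^\infty(\mu)$. Suppose that, for all large $N$, $\{f_N,A\}=0$ in $\mathcal D'(E_N)$ for every symmetric polynomial $A$ on $E_N$. Then $f$ is a function of $M$. If this also holds for $A=\Re u_0$, then $f$ is constant.
\end{lemma}

\begin{proof}
Taking $A=|u_n|^2$ shows that $f_N$ depends only on the actions $I_n=|u_n|^2$. Let $\alpha$ be an integer vector with $\sum\alpha_n=0$ and $\sum\alpha_nn=0$. The monomial $A=u^{\alpha_+}\bar u^{\alpha_-}$ gives $\alpha\cdot\partial_If_N=0$ on the open orthant. By convexity, $f_N=F_N(M_N,P_N)$ with $F_N$ bounded.

Fix $N_0$ and $p\in\R^2$, and set $Z_N=(M_N-M_{N_0},P_N-P_{N_0})$. We claim that the total variation distance between the laws of $Z_N$ and $Z_N+(0,p)$ tends to zero. Choose $N_1$ such that $Z_{N_1}$ has a density. Define $\kappa_N\to\infty$ by
\[
\sum_{N_1<|n|\le N}\omega_n^{-2}\,n\otimes n=\kappa_N\,\mathrm{Id}.
\]
For these $n$, multiply the exponential variable $I_n$ by $1+p\cdot n/(\kappa_N\omega_n)$. This change of law has relative entropy $O(\kappa_N^{-1})$. It changes $Z_N$ by a vector with mean $(0,p)$ and variance $O(\kappa_N^{-1})$. The fluctuating part of this vector is negligible in total variation, thanks to the independent summand $Z_{N_1}$. This proves the claim.

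Now $F_{N_0}=\E F_N(\cdot+Z_N)$ almost everywhere on the range of $(M_{N_0},P_{N_0})$. Hence $F_{N_0}$ does not depend on the momentum, and $f_N=F_N(M_N)$ for all large $N$. Let $F$ be a weak-$*$ limit point of $(F_N)$. The density of $M_N-M_{N_0}$ converges in $L^1$, so $f_{N_0}=\E_\mu[F(M)\,|\,u_{\le N_0}]$. Thus $f=F(M)$. Finally, a function of $M_N$ that does not depend on $\Im u_0$ is constant.
\end{proof}

\section{Generic well-posedness and persistence of invariant sets}\label{S3}
For $R'\in\CC$, equation \eqref{eq} is a globally Lipschitz finite-dimensional system, times a linear one. Its flow $\Phi^{R'}$ preserves $\rho_{R'}$. By (A1), each $\rho_R$ is equivalent to $\mu$ and depends continuously on $R$ in total variation.

\begin{lemma}\label{L1}
Theorem \ref{T1}\,\textup{(i)} holds on a $G_\delta$ set $\X_0\supset\CC$. On $\X_0$, each Fourier coefficient of $\Phi^R_t$ depends continuously on $R$ in $\mu$-measure, locally uniformly in $t$.
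\end{lemma}

\begin{proof}
Fix $R'\in\CC$ and $j\in\mathbb N$. Let $N\ge j$ be such that $R'$ depends only on $u_{\le N}$. If $u$ is an equilibrium solution for $R\in\X$, Gronwall's inequality gives
\[
\E\sup_{|t|\le j}\big|(u(t)-\Phi_t^{R'}u(0))_{\le N}\big|\le C(R',j,N)\sum_{|n|\le N}\|\partial_{\bar u_n}(R-R')\|_{L^1(\rho_R)} .
\]
By (A1), the right-hand side is less than $j^{-2}$ on an open neighborhood $\U_j(R')$ of $R'$. Set $\X_0=\bigcap_j\bigcup_{R'}\U_j(R')$.

Let $R\in\X_0$, and let $R_i\to R$ with $R_i\in\CC$. For each $j$, the interaction $R$ and all but finitely many $R_i$ lie in a common $\U_j(R')$. Hence the flows $\Phi^{R_i}$ are Cauchy in measure. Their limit $\Phi^R$ preserves $\rho_R$, since $\rho_{R_i}\to\rho_R$. Approximating by bounded continuous functions, we get $g\circ\Phi^{R_i}_t\to g\circ\Phi^R_t$ in measure for every measurable $g$. This yields the group law and, with (A1), the equation. Uniqueness and continuity in $R$ follow from the same displayed inequality.
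\end{proof}

To obtain weak mixing, we work with the doubled flow $\widehat\Phi^R=\Phi^R\times\Phi^R$ and the measure $\widehat\rho_R=\rho_R\otimes\rho_R$.

\begin{lemma}\label{L2}
There is a residual set $\X_1\subset\X_0$ with the following property. Let $R\in\X_1$, let $A$ be invariant under $\widehat\Phi^R$, and let $\delta>0$. Then there are a continuous cylindrical function $0\le\psi\le1$ and a neighborhood $\U$ of $R$ such that $\|\psi-\ind_A\|_{L^2(\widehat\rho_R)}<\delta$ and
\begin{equation}\label{persist}
\sup_{t\in\R}\|\psi\circ\widehat\Phi_t^{R'}-\psi\|_{L^2(\widehat\rho_{R'})}\le3\delta\qquad\text{for all }R'\in\U\cap\CC .
\end{equation}
\end{lemma}

\begin{proof}
Take a countable family of continuous cylindrical functions $\psi$ that is dense in measure among the functions with values in $[0,1]$. Let $d_\psi(R)$ be the distance in $L^2(\widehat\rho_R)$ from $\psi$ to the invariant functions. By the mean ergodic theorem,
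\[
d_\psi(R)^2=\|\psi\|^2-\inf_{T>0}\Big\|\frac1T\int_0^T\psi\circ\widehat\Phi_t^R\,dt\Big\|^2 .
\]
By Lemma \ref{L1}, $d_\psi$ is lower semicontinuous on the Baire space $\X_0$. Let $\X_1$ be the residual set of points at which all the $d_\psi$ are continuous. If $R\in\X_1$ and $\|\psi-\ind_A\|<\delta$, then $d_\psi<\delta$ near $R$. This implies \eqref{persist}.
\end{proof}

\section{Proof of Theorem \ref{THM:generic}}\label{S4}
\makeatletter\def\@currentlabel{1.3}\makeatother\label{THM:generic}
Let $W\in\CC$ be compactly supported in the finitely many modes on which it depends, and let $\chi_s$ be its Hamiltonian flow. On the doubled space, $\chi_s$ acts on the first factor only.

\begin{proposition}\label{P1}
Let $R\in\X_1$. Every invariant set $A$ of $\widehat\Phi^R$ is invariant under $\chi_s$.
\end{proposition}

\begin{proof}
Fix a small $\delta>0$, and take $\psi$ and an open $\U$ from Lemma \ref{L2}. Let $R'\in\U\cap\CC$ be close to $R$. Let $E$ be a finite set of modes containing those of $R'$, $W$, and $\psi$. On $\C^E$, let $H'$ be the Hamiltonian $H_0+R'$, with flow $\phi_t$ and Gibbs measure $\nu$. Norms are taken in $L^2(\nu\otimes\nu)$. On the doubled space, $\phi_t$ acts on both factors, and $H'$ is evaluated on the first. \emph{The constants $c$ and $C$ depend only on $R$ and $W$.}

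\smallskip\noindent{\bf $\bullet$ Step 1: a Markov chain.}
The operators
\[
\TT_sg=(g\circ\chi_s)\,e^{-(H'\circ\chi_s-H')/2}
\]
form a unitary group, with generator $g\mapsto\{g,W\}-\frac12\{H',W\}g$. By (A1), the first two powers of this generator, applied to the function $1$, are bounded in norm uniformly for $R'$ near $R$. Hence
\begin{equation}\label{T1bd}
\|\TT_s1-1\|\le C|s|,\qquad\|\TT_s1+\TT_{-s}1-2\|\le Cs^2 .
\end{equation}
Let $T_0>0$ and $n\in\mathbb N$, and define $\eps$ by $n\eps^2=\delta$. Let $z_0$ have law $\nu\otimes\nu$, and set
\[
z_{j+1}=\phi_{T_0}\chi_{\pm\eps}z_j,\qquad Y_j=e^{-(H'(z_j)-H'(z_0))/2},
\]
with independent uniform signs. Put $Ug=g\circ\phi_{T_0}$ and $Q=\frac12(\TT_\eps+\TT_{-\eps})U$. Then
\begin{equation}\label{unit}
Q^jg(z_0)=\E[Y_jg(z_j)\,|\,z_0],\qquad\E|Y_jg(z_j)|^2=\|g\|^2 .
\end{equation}
We have $Y_{j+1}-Y_j=Y_j\cdot(\TT_{\pm\eps}1-1)(z_j)$. By \eqref{T1bd} and \eqref{unit}, this is the sum of a martingale increment of norm at most $C\eps$ and a predictable term of norm at most $C\eps^2$. Doob's inequality gives
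\begin{equation}\label{doob}
\E\max_{j\le n}|Y_j-1|^2\le C\delta,\qquad\max_{j\le n}\|Q^j1-1\|\le C\delta .
\end{equation}
Choose $B$ with $\nu(H'>B)\le\delta$. Let $\mathcal B$ be the event that $H'(z_0)>B$ or $\max_{j\le n}|Y_j-1|>\frac1{100}$. By \eqref{doob} and the Cauchy-Schwarz inequality,
\begin{equation}\label{bad}
\E[\ind_{\mathcal B}Y_j]\le C\delta .
\end{equation}

\smallskip\noindent{\bf $\bullet$ Step 2: a Hamiltonian realization of the chain.}
We show that, for some $T_0$ and arbitrarily large $n$,
\begin{equation}\label{key}
\E\big[\ind_{\mathcal B^c}|\psi(z_j)-\psi(z_0)|\big]\le C\delta\qquad\text{for all }j\le n .
\end{equation}
Let $k\ge1$ be given by (A2) for $R'$ and $\U$, and set $D=2k+2$. For $K$ large, consider the following quadruples of modes, which lie outside $E$:
\begin{align*}
\mathbf n^0&=\big((4K,0),(3K,0),(K,0),(2K,0)\big),\\
\mathbf n^j&=\big((K+j,1),(K+j,2),(-K-j,2),(-K-j,1)\big),\qquad1\le j\le D .
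\end{align*}
In each quadruple, the alternating sum of the modes vanishes. The alternating sum of the $\omega_n$ equals $\Omega=4K^2$ for $\mathbf n^0$, and zero for the others. Set $T_0=2\pi/\Omega$.

For these modes, write $u_n=\sqrt{I_n}e^{-i\theta_n}$. Define $s\in[0,T_0)$ and $\vartheta\in(\R/\Z)^D$ by requiring that $\Omega s$ and $2\pi\vartheta_j$ be the alternating sums of the angles in $\mathbf n^0$ and $\mathbf n^j$. The functions $I_n$, $s$, and $\vartheta$ are symmetric.

Let $q$ be a large integer. Set $n=q^D$ and $\varrho=(q^{-1},\dots,q^{-D})$. The cubes $l\varrho+[0,1/q)^D$, $l\in\Z/n\Z$, tile $(\R/\Z)^D$. Indeed, let $l\not\equiv l'$, and let $j\le D$ be minimal with $q^j\nmid l-l'$. Then the $j$th coordinate of $(l-l')\varrho$ is a nonzero multiple of $1/q$ modulo one. So the cubes are disjoint, and their total volume is one.

Fix $\xi_0\in C_c^\infty((0,1)^D)$, equal to one on an open set of measure at least $\frac12$. Given signs $(\sigma_l)_{l\in\Z/n\Z}$, let $\xi$ be equal to $\sigma_l\xi_0(q(\cdot-l\varrho))$ on the $l$th cube. We call the image of the above open set the \emph{plateau} of that cube. We also fix three cutoff functions.
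\begin{itemize}
\item $\eta\in C_c^\infty((T_0/2,T_0))$ is nonnegative with integral one.
\item $\zeta\in C_c^\infty(\R)$ equals one on $[\inf H',B+1]$.
\item $\kappa(I)$ is smooth and compactly supported in the open orthant. It equals one near the box where $\omega_nI_n\in[1,4]$ on $\mathbf n^0$ and $\omega_nI_n\in[\frac1{100D},100D]$ on the other quadruples. It vanishes if $\omega_nI_n\ge5$ for a mode of $\mathbf n^0$.
\end{itemize}
Write $x\in\C^E$ for the modes in $E$, and $I^j$ for the action of the first mode of $\mathbf n^j$. Define
\[
h=\kappa(I)\Big(\Omega\sum_{j=1}^Dq^{-j}I^j+\eps\,\zeta(H'(x))\,\eta(s)\,\xi\big(\vartheta-s\varrho/T_0\big)\,W(\phi_{-s}x)\Big).
\]
Then $h\in\CC$, in the general as well as in the symmetric case. Since $\eps=\sqrt\delta\,q^{-k-1}$, we have $\|h\|_{C^k}=O(q^{-1})$ as $q\to\infty$, uniformly in the signs. For large $q$, we thus have $R'+h\in\U$ and $\rho_{R'+h}\ge\frac12\rho_{R'}$.

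Let $\mathcal O$ be the set of initial data for the doubled flow such that:
\begin{itemize}
\item in the first copy, $\omega_nI_n\in[2,3]$ on $\mathbf n^0$, the other actions lie in their box, $s=s_0\in[0,T_0/4]$, and $\vartheta-s_0\varrho/T_0$ lies in a plateau;
\item in the second copy, $\omega_nI_n>6$ for the first mode of $\mathbf n^0$.
\end{itemize}
Under $\widehat\rho_{R'}$, this event is independent of the modes in $E$. Its probability is bounded below by an absolute constant.

Let us compute the flow of $R'+h$ on $\mathcal O$. In the second copy, $h$ vanishes near the whole trajectory, so $x$ follows $\phi_t$. In the first copy, as long as $\kappa$ and $\zeta$ are locally equal to one, Hamilton's equations give
\[
\dot s=1,\qquad\dot\vartheta=\varrho/T_0 .
\]
The point $\vartheta-s\varrho/T_0$ is therefore constant during each period, and moves to the plateau of the next cube when $s$ returns to zero. There $\nabla\xi=0$, so the actions in $\mathbf n^1,\dots,\mathbf n^D$ are constant. During the period spent in the $l$th cube, $z=\phi_{-s}x$ follows the Hamiltonian $\eps\sigma_l\eta(s)W$. Consequently, the doubled trajectory satisfies
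\[
x(jT_0)=\phi_{s_0}z_j\qquad(j\le n),
\]
where $z_j$ is the chain of Step 1, driven by $n$ consecutive signs.

It remains to check that the cutoffs stay inactive on $\mathcal B^c$. On this event, $H'$ changes by at most $0.021+o(1)$, as $q\to\infty$. The actions in $\mathbf n^0$ change by a multiple $J(1,-1,1,-1)$. By conservation of the total energy, $\Omega J$ is the opposite of the change in $H'$, up to $o(1)$. Since $\omega_n\le17K^2$ on $\mathbf n^0$, each $\omega_nI_n$ changes by less than $\frac12$. A continuity argument concludes.

Now apply \eqref{persist} to $R'+h$, restrict to $\mathcal O$, and average over the signs. We obtain
\[
\E\big[\ind_{\mathcal B^c}|\psi(\phi_{s_0}z_j)-\psi(\phi_{s_0}z_0)|\big]\le C\delta,
\]
where $s_0$ is independent of the chain. By \eqref{persist} for $R'$, we have $\|\psi\circ\phi_{s_0}-\psi\|\le3\delta$. Since $Y_j\ge\frac12$ on $\mathcal B^c$, \eqref{unit} allows us to remove $\phi_{s_0}$ from both terms. This proves \eqref{key}.

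\smallskip\noindent{\bf $\bullet$ Step 3: regularity along $\chi_s$.}
By \eqref{unit}, for $j\le n$,
\[
\jb{\psi,Q^j\psi}-\|\psi\|^2=\jb{\psi^2,Q^j1-1}+\E\big[\psi(z_0)\big(\psi(z_j)-\psi(z_0)\big)Y_j\big].
\]
By \eqref{doob}, \eqref{bad}, and \eqref{key}, the right-hand side is at least $-C\delta$. As $Q$ is a contraction, it follows that
\[
\|Q^j\psi-\psi\|^2\le C\delta,\qquad\|\psi\|^2-\|Q^n\psi\|^2\le C\delta .
\]
The parallelogram law gives $\|g\|^2-\|Qg\|^2=\frac14\|(\TT_{2\eps}-1)Ug\|^2$. By telescoping, there is $j<n$ such that $g=UQ^j\psi$ satisfies
\[
\|(\TT_{2\eps}-1)g\|^2\le C\delta/n=C\eps^2 .
\]
Hence $\|(\TT_s-1)g\|\le C|s|$ for all $s\in2\eps\Z$. Moreover, $\|g-\psi\|\le C\sqrt\delta$. Letting $q\to\infty$ and using \eqref{T1bd}, we get
\[
\|\psi\circ\chi_s-\psi\|\le C(|s|+\sqrt\delta)\qquad\text{for all }s .
\]
We let $R'\to R$, and then $\delta\to0$. Since $\chi_s$ is nonsingular, we arrive at
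\begin{equation}\label{quad}
\widehat\rho_R(A\,\triangle\,\chi_s^{-1}A)\le Cs^2 .
\end{equation}

The density of $\widehat\rho_R\circ\chi_s$ with respect to $\widehat\rho_R$ is $\exp(-\int_0^s\{H_0+R,W\}\circ\chi_r\,dr)$. For $0\le s\le1$, it is bounded below by a function $w>0$ that does not depend on $s$. Splitting $[0,s]$ into $l$ equal parts, we deduce from \eqref{quad} that
\[
\int w\,|\ind_A\circ\chi_s-\ind_A|\,d\widehat\rho_R\le l\cdot C(s/l)^2\longrightarrow0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Part (i) is Lemma \ref{L1}. Let $R\in\X_1$, and let $A$ be invariant under $\widehat\Phi^R$. Apply Proposition \ref{P1} to the real and imaginary parts of monomials, symmetric ones in the symmetric case, multiplied by cutoffs in $M_N$. A countable family of such $W$ suffices. So, for almost every $u'$, Lemma \ref{L0} applies to $\ind_A(\cdot,u')$.

In the general case, $\ind_A$ does not depend on the first variable, nor, by symmetry, on the second. The doubled flow is ergodic, which is (ii). In the symmetric case, we take $A$ to depend on the first variable only, and find that $\ind_A$ is a function of $M$. Conversely, $M$ is conserved by $\Phi^{R'}$ for $R'\in\CC$, hence by $\Phi^R$. Birkhoff's theorem gives (iii).
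\end{proof}

\section{Rigidity of conserved quantities}\label{S5}
Write $u_0=a+ib$ and $H=H_0+V$. Set
\[
L=\{\cdot,H\},\qquad D_A\varphi=\{A,\varphi\}-\varphi\,LA .
\]
Note that $D_b\varphi=-\frac12(\partial_a\varphi-\varphi\,\partial_aH)$.

\begin{proposition}\label{P2}
Let $(f_\tau)_{\tau\in\R}$ be a bounded family of real functions in $L^\infty(\mu)$, and set $\jb\varphi_\tau=\int f_\tau\varphi\,d\rho$. Suppose that, for all polynomials $\varphi$,
\begin{equation}\label{hyp}
\tfrac d{d\tau}\jb\varphi_\tau=\jb{L\varphi}_\tau,\qquad\jb{D_b\varphi}_\tau=0 .
\end{equation}
Then $f_\tau(u)$ is a constant, independent of $\tau$ and $u$.
\end{proposition}

\subsection{A calculus of polynomials}
Let $t\to0$ be a small parameter, and let $K=\lceil t^{-3}\rceil$. From now on, the notation $O(t^r)$ allows a factor $|\log t|^C$.

Consider a family $A=(A_t)$ of polynomials on $E_K$. We write $A=O(t^r)$ if its coefficients are $O(t^r)$, while the degrees and the total momenta $\pm n_1\pm n_2\pm\cdots$ of its monomials stay bounded. For example, $W^K_{p,q}=O(1)$. Orders add under products. They also add under Poisson brackets, because the contracted index is determined, up to finitely many choices, by the other ones.

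\begin{lemma}\label{L3}
If $A=O(t^r)$, then $\|A\|_{L^p(\mu)}=O(t^r)$ for $p<\infty$, and $\|\{A,V-V_K\}\|_{L^2(\mu)}=O(t^{r+3})$.
\end{lemma}

\begin{proof}
By Wick's formula, the $L^2(\mu)$ product of two monomials is nonnegative. So the $L^2$ norm of a polynomial can only increase when its coefficients are replaced by upper bounds for their moduli. The first claim follows by comparison with the Fourier coefficients of $u_{\le K}^p\bar u_{\le K}^q$, and by hypercontractivity. In the same way, the gradient of $A$, evaluated at any point $x$, is $O(t^r)$ in $L^p(\mu)$.

Let $v=u-u_{\le K}$. Then $\{A,V-V_K\}$ is a finite sum of terms $\int Z:\!v^p\bar v^q\!:dx$ with $j=p+q\ge1$. Here $Z$ depends only on $u_{\le K}$, and is $O(t^r)$ in $L^2(\mu\otimes dx)$. Given $u_{\le K}$, the second moment of such a term is at most $C\|Z\|_{L^2_x}^2\|g^{*j}\|_{\ell^\infty}$, where $g_n=\omega_n^{-1}\ind_{|n|>K}$. By Young's inequality, $\|g^{*j}\|_{\ell^\infty}\le\|g\|^j_{\ell^{j/(j-1)}}\lesssim K^{-2}$.
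\end{proof}

Let $L_0=\{\cdot,H_0\}$, $L_1=\{\cdot,V_K\}$, and $L_K=L_0+L_1$. Define $D^K_A$ as $D_A$, with $L_K$ in place of $L$. Lemma \ref{L3} and \eqref{hyp} give, uniformly in $\tau$,
\begin{equation}\label{liou}
\tfrac d{d\tau}\jb A_\tau=\jb{L_KA}_\tau+O(t^3)\qquad\text{for }A=O(1).
\end{equation}
The linear flow $U_s=e^{sL_0}$ only changes the phases of the coefficients. We set $\A=\frac1t\int_0^tU_s\,ds$.

For $r=0,1,2$, let $\G_r$ be the set of families $A=O(1)$ for which there is $\tilde A=A+O(t)$ such that
\[
L_K\tilde A=O(t^{-r}),\qquad\sup_\tau|\jb{D^K_{\tilde A}\varphi}_\tau|=O(t^{3-r})\quad\text{for every }\varphi=O(1).
\]
These sets increase with $r$, and are stable under linear combinations with $O(1)$ coefficients. We have the identities
\[
D^K_{AB}\varphi=D^K_A(B\varphi)+D^K_B(A\varphi),\qquad D^K_{\{A,B\}}=D^K_AD^K_B-D^K_BD^K_A .
\]
Hence each $\G_r$ is an algebra, and $\{\G_r,\G_{r'}\}\subset\G_{r+r'}$ for $r+r'\le2$.

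Let $\K$ be the algebra of $L^2(\mu)$-limits of families in $\G_2$. For every $A\in\K$ and every polynomial $\varphi$, we have, in integrated form,
\begin{equation}\label{kms}
\tfrac d{d\tau}\jb{A\varphi}_\tau=\jb{\{A,\varphi\}+A\,L\varphi}_\tau .
\end{equation}
To see this, apply \eqref{liou} to $\tilde A\varphi$, and write $\varphi L_K\tilde A=\{\tilde A,\varphi\}-D^K_{\tilde A}\varphi$. We can pass to the limit because, at bounded degree, convergence in $L^2(\mu)$ implies convergence of the partial derivatives in every $L^p(\mu)$.

\begin{lemma}\label{L4}
Let $\ell\in\{a,b\}$ satisfy $\jb{D_\ell\varphi}_\tau=0$ for all $\varphi$ and $\tau$. Then $\ell\in\G_0$ and $\A L_K\ell\in\G_1$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{L3}. For $|s|\le t$, let $\Theta_s$ be the Dyson series of $e^{sL_K}$, truncated at order three in $L_1$:
\[
\Theta_s=\sum_{j=0}^3\int_0^s\!\int_0^{s_1}\!\!\cdots\!\int_0^{s_{j-1}}U_{s-s_1}L_1U_{s_1-s_2}\cdots L_1U_{s_j}\,ds_j\cdots ds_1 .
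\]
Its $j$th term $\Theta^{(j)}_s$ maps $O(1)$ to $O(t^j)$. As a formal power series in $L_1$, the full series is a group that preserves products and brackets. Hence, on families that are $O(1)$, $\Theta_s$ has these properties up to errors $O(t^3)$. Differentiating, we also find
\[
\partial_s\Theta_s=L_K\Theta_s-L_1\Theta^{(3)}_s=\Theta_sL_K-\Theta_s^{(3)}L_1 .
\]
Together with \eqref{liou}, this gives $\jb{\Theta_sB}_\tau=\jb B_{\tau+s}+O(t^3)$ for $B=O(1)$. It also gives $L_K\Theta_t\ell=\Theta_tL_K\ell+O(t^3)=O(1)$. Therefore, for $\varphi=O(1)$,
\[
\jb{D^K_{\Theta_t\ell}\varphi}_\tau=\jb{\Theta_tD^K_\ell\Theta_{-t}\varphi}_\tau+O(t^3)=\jb{D^K_\ell\Theta_{-t}\varphi}_{\tau+t}+O(t^3)=O(t^3).
\]
The family $\tilde A=(\Theta_t\ell-\ell)/t=\A L_K\ell+O(t)$ thus has the required properties.
\end{proof}

\subsection{Renormalized brackets}
\begin{lemma}\label{L5}
In $L^2(\mu)$, we have $\A W^K_{p,q}=W_{p,q}+O(t^{1/6})$. Moreover, there are scalars $\kappa_j=O(1)$ such that, in $L^2(\mu)$,
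\[
\{\A W^K_{p,q},\A W^K_{p',q'}\}=-i(pq'-qp')W_{p+p'-1,q+q'-1}+\sum_{j\ge2}\kappa_jW_{p+p'-j,q+q'-j}+O(t^{1/6}).
\]
Terms with a negative index are absent.
\end{lemma}

\begin{proof}
Let $\Lambda=t^{-1/6}$. We repeatedly use the following bound. If a sum of a fixed number of frequencies is prescribed and $O(\Lambda)$, and one frequency exceeds $\Lambda'\ge\Lambda$, then the sum of the weights $\prod\omega^{-1}$ is $O(\Lambda'^{-2})$, provided that the prescribed value is zero or $\Lambda'\gg\Lambda$. Indeed, two of the frequencies are then $\gtrsim\Lambda'$.

In particular, for a combination of Wick monomials with zero momentum and $O(1)$ coefficients, the terms with a frequency above $\Lambda$ are $O(\Lambda^{-1})$ in $L^2(\mu)$. The operator $\A$ multiplies a monomial of time frequency $\Omega$ by $e(t\Omega)$, where $e(y)=\int_0^1e^{-iys}ds$. The first claim follows, since $t\Lambda^2=t^{2/3}$.

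Expand the bracket by Wick's theorem. A term with $j$ internal lines $k_1,\dots,k_j$, counting the line of the bracket itself, is a combinatorial multiple of
\[
\Gamma=\sum_{\sum\pm k_i=\nu}\Omega\prod_{i=1}^j\omega_{k_i}^{-1}\;e(t(\Omega+\Omega_1))\,e(t(\Omega_2-\Omega)),\qquad\Omega=\sum_i\pm\omega_{k_i},
\]
times the Wick monomial in the external frequencies. The factor $\Omega$ arises because any internal line can be the line of the bracket, and that line carries no covariance. The quantities $\nu$, $\Omega_1$, and $\Omega_2$ depend only on the external frequencies. Since
\begin{equation}\label{split}
\Omega\prod_i\omega_{k_i}^{-1}=\sum_i\pm\prod_{l\ne i}\omega_{k_l}^{-1},
\end{equation}
we have $\Gamma=O(1)$. So we may assume that the external frequencies are at most $\Lambda$. Then $|\nu|\lesssim\Lambda$ and $|\Omega_1|+|\Omega_2|\lesssim\Lambda^2$.

For $j=1$, we have $\Gamma=\pm1+O(t\Lambda^2)$, which gives the leading term. Let $j\ge2$, and set $\Lambda'=t^{-2/3}$. Since $|\Omega\,e(t(\Omega+\Omega_1))|\lesssim t^{-1}$, the terms with $\max|k_i|>\Lambda'$ contribute $O(t^{-1}\Lambda'^{-2})=O(t^{1/3})$.

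For the other terms, use \eqref{split}. In the $i$th summand, take the $k_l$ with $l\ne i$ as free variables, and replace $\nu,\Omega_1,\Omega_2$ by zero. The factors $e(\cdot)$ change by $O(t\Lambda\Lambda')=O(t^{1/6})$. The condition $|k_i|\le\Lambda'$ is affected only when $k_i$ lies in an annulus of radius $\Lambda'$ and width $O(\Lambda)$. In that case some other $|k_l|\gtrsim\Lambda'$, and the contribution is $O(\Lambda/\Lambda')$. Thus, up to $O(t^{1/6})$, $\Gamma$ does not depend on the external frequencies.
\end{proof}

\begin{lemma}\label{L6}
The algebra $\K$ contains $V$, as well as $W_{p,0}$ and $W_{0,p}$ for $p=1,2,3$.
\end{lemma}

\begin{proof}
By Lemma \ref{L4}, $b\in\G_0$ and $\A\,\partial_a(H_0+V_K)\in\G_1$. For $\ell\in\{a,b\}$ and $B=O(1)$, we have $\{\ell,\A B\}=\A\{\ell,B\}+O(t)$. Take $2m-2$ brackets with $b$. Since $\partial_a^{2m-1}(H_0+V_K)$ is a nonzero multiple of $a$, we find that $a\in\G_1$. Identity \eqref{kms} with $A=a$, compared with \eqref{hyp}, now gives $\jb{D_a\varphi}_\tau=0$.

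Lemma \ref{L4} therefore applies to both $a$ and $b$. Brackets with $a$ and $b$ produce all the derivatives in $u_0$ and $\bar u_0$. Hence
\[
\A W^K_{p,q}\in\G_1\qquad\text{for }p,q\le m,\ (p,q)\ne(m,m).
\]
Apply Lemma \ref{L5} to the pair $W_{m,m-1}$, $W_{1,2}$, for which $pq'-qp'=m+1$. The divergent terms are multiples of $W_{j,j}$ with $j<m$, and we subtract the corresponding multiples of $\A W^K_{j,j}$. This shows that $V\in\K$. The pair $W_{2,0}$, $W_{2,1}$ gives $W_{3,0}\in\K$. Finally, $\K$ is stable under complex conjugation.
\end{proof}

\subsection{Proof of Proposition \ref{P2}}
\noindent{\bf $\bullet$ Step 1: reduction to the linear flow.}
Let $W\in\K$. Apply \eqref{kms} to $WV^j/j!$ and sum over $j$. The series converge by \eqref{nelson}, since $e^{|V|-V}\le1+e^{-2V}$. The terms containing $\{V,\varphi\}$ cancel, and we obtain
\begin{equation}\label{gauss}
\frac d{d\tau}\int f_\tau W\varphi\,d\mu=\int f_\tau\big(\{W,\varphi\}+WL_0\varphi\big)\,d\mu .
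\end{equation}
For $W=1$, this says that $\int f_\tau\varphi\,d\mu=\int f\,U_\tau\varphi\,d\mu$, where $f$ is the function at time zero. It remains to show that $f$ is constant.

Decompose $W=\sum_{\Omega\in\Z}W^\Omega$, with $L_0W^\Omega=-i\Omega W^\Omega$. Take a monomial $\varphi$ in \eqref{gauss}, and compare the Fourier coefficients in $\tau$. We find that $A=W^\Omega$ satisfies
\begin{equation}\label{comm}
\int f\big(\{A,\varphi\}-\varphi L_0A\big)\,d\mu=0\qquad\text{for all polynomials }\varphi .
\end{equation}
The polynomials $A$ satisfying \eqref{comm} form a Lie algebra $\mathfrak g$. Hermite functions are dense in the Schwartz space, so $\{A,f_N\}=0$ in $\mathcal D'(E_N)$ whenever $A\in\mathfrak g$ depends only on $u_{\le N}$.

\smallskip\noindent{\bf $\bullet$ Step 2: the Lie algebra.}
Let $v_\lambda=\pi_\lambda u$ be the projection of $u$ onto the shell $|n|^2=\lambda$. By Lemma \ref{L6}, $\mathfrak g$ contains $u_0$, $\bar u_0$, $\int v_\lambda^2$, $\int\bar v_\lambda^2$, and the polynomials $W^\Omega_{3,0}$.

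The brackets with $\int v_\lambda^2$ and $\int\bar v_\lambda^2$ generate an action of $\mathfrak{sl}_2$ on the pair $(v_\lambda,\bar v_\lambda)$, which fixes the other shells. Its diagonal elements split $W^\Omega_{3,0}$ into the individual terms $\int v_{\lambda_1}v_{\lambda_2}v_{\lambda_3}$. Its lowering operators replace any factor $v_\lambda$ by $\bar v_\lambda$. Next, for some integer $c\ge1$,
\[
\Big\{\int v_{\lambda_1}\cdots v_{\lambda_k}v_\lambda,\int\bar v_\lambda v_{\lambda'}v_{\lambda''}\Big\}=-ic\int\pi_\lambda(v_{\lambda_1}\cdots v_{\lambda_k})\,v_{\lambda'}v_{\lambda''}.
\]
Summing over $\lambda$ removes the projection. By induction on the degree, $\mathfrak g$ contains
\[
A_P(u)=\int P(\Psi_u(x))\,dx,\qquad\Psi_u=(\Re v_\lambda,\Im v_\lambda)_{\lambda\le N^2},
\]
for every polynomial $P$ and every $N$.

\smallskip\noindent{\bf $\bullet$ Step 3: the rank of the Lie algebra.}
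Let $N\ge7$. Let $\mathcal O$ be the open set of $u\in E_N$ such that:
\begin{itemize}
\item[(a)] the five vectors $\partial^\alpha\Psi_u(0)$, $1\le|\alpha|\le2$, are linearly independent;
\item[(b)] $\Psi_u(x)\ne\Psi_u(0)$ for all $x\ne0$.
\end{itemize}
Its complement has codimension at least two. To see this, consider the six real functions coming from the shells $\lambda=k^2+1$, $k=2,4,6$. Each shell contains $(\pm k,\pm1)$ and $(\pm1,\pm k)$. No nonzero quadratic polynomial without constant term vanishes at these points, so the five derivatives of each function can be prescribed freely. If (a) fails, a $5\times6$ matrix has rank less than five, which is a condition of codimension two. Each shell also generates $\Z^2$. So the failure of (b) at a given $x$ imposes six independent linear conditions, while $x$ has only two parameters.

Let $u\in\mathcal O$, and let $w\in E_N$ be annihilated by all the differentials $dA_P(u)$. Then $\int\nabla P(\Psi_u)\cdot\Psi_w\,dx=0$ for all $P\in C^1$. By (a) and (b), the image of $\Psi_u$ is an embedded surface near $\Psi_u(0)$. Taking $P$ supported there and vanishing on the surface, we see that $\Psi_w$ is tangent to it. So $\Psi_w=\xi\cdot\nabla\Psi_u$ near $0$, for a smooth real vector field $\xi$. Applying $\Delta+\lambda$ to each component gives
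\[
2\sum_{i,j}\partial_i\xi_j\,\partial_{ij}\Psi_u+\Delta\xi\cdot\nabla\Psi_u=0 .
\]
By (a), $\partial_i\xi_j+\partial_j\xi_i=0$, and so $\xi=\xi_0+cx^\perp$. By analyticity, $w=\xi\cdot\nabla u$ on all of $\R^2$, and periodicity forces $c=0$.

Thus, on $\mathcal O$, the $dA_P$ span the annihilator of the two-dimensional space of infinitesimal translations. If $A$ is any translation invariant polynomial on $E_N$, then $dA$ is locally a combination of the $dA_P$ with smooth coefficients. Hence $\{A,f_N\}=0$ on $\mathcal O$. This equation says that a locally bounded vector field is divergence free. It therefore extends across the closed set $\mathcal O^c$, whose Hausdorff measure of codimension one is zero. By Lemma \ref{L0}, $f$ is constant. \qed

\section{Proof of Theorem \ref{THM:bath}}
\makeatletter\def\@currentlabel{1.4}\makeatother\label{THM:bath}
The generator of \eqref{scgl} is $L_N+\gamma S_N$, where
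\[
L_N=\{\cdot,H_0+V_N\},\qquad S_N=\tfrac12\big(\partial_a-\partial_a(H_0+V_N)\big)\partial_a .
\]
Fix a real bounded continuous cylindrical function $\varphi$, and take $N$ large. Define $f^N_t$ by
\[
\E[\varphi(u^{\gamma,N}(0))\,\psi(u^{\gamma,N}(t))]=\int f^N_t\psi\,d\rho_{V_N}\qquad\text{for all }\psi .
\]
Then $|f_t^N|\le\|\varphi\|_\infty$, and $f^N$ is a weak solution of the Fokker-Planck equation. Since $L_N$ is antisymmetric and $S_N$ is symmetric, we have the energy inequality
\begin{equation}\label{energy}
\gamma\int_0^\infty\|\partial_af^N_t\|^2_{L^2(\rho_{V_N})}\,dt\le\|\varphi\|_\infty^2 .
\end{equation}
This is a standard finite-dimensional fact, obtained by adding a small Langevin term on all the modes $|n|\le N$ and then removing it.

\smallskip\noindent{\bf $\bullet$ Mixing.}
Along the subsequence defining $u$, the functions $f^N_t$ converge weakly-$*$ to the corresponding function $f_t$ for $u$. By \eqref{nelson}, for all polynomials $\psi$,
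\[
\tfrac d{dt}\jb\psi_t=\jb{L\psi}_t-\gamma\jb{D_b\,\partial_a\psi}_t .
\]
By \eqref{energy} and an integration by parts, $t\mapsto\jb{D_b\psi}_t$ belongs to $L^2(\R_+)$.

Let $t_k\to\infty$. The functions $t\mapsto\jb\psi_t$ are Lipschitz. So, along a subsequence, $f_{t_k+\tau}$ converges weakly-$*$ for every $\tau\in\R$, and the limit satisfies \eqref{hyp}. By Proposition \ref{P2}, it is a constant. This constant is $\int\varphi\,d\rho$, because $\jb1_t$ does not depend on $t$. Hence $f_t\rightharpoonup\int\varphi\,d\rho$. By stationarity and density, (i) follows.

\smallskip\noindent{\bf $\bullet$ Inviscid limit.}
We may assume that $\psi$ is real, and we take $\varphi=\psi$. Fix $0<s\le1$, and let $g_k$ be the average of $f_t^{N_k}$ over $t\in[0,sT_k]$, with viscosity $\gamma_k$. By \eqref{energy},
\[
\|\partial_ag_k\|^2\le\frac{\|\psi\|_\infty^2}{s\gamma_kT_k}\longrightarrow0 .
\]
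Moreover, $\int g_k\,(L_{N_k}+\gamma_kS_{N_k})\chi\,d\rho_{V_{N_k}}=O(T_k^{-1})$ for every polynomial $\chi$. Every weak-$*$ limit point of $(g_k)$ is therefore a time-independent solution of \eqref{hyp}. By Proposition \ref{P2}, it equals $\int\psi\,d\rho$.

Let $c_k(t)$ be the autocovariance of $\psi(u^{\gamma_k,N_k}(t))$. We have shown that $T_k^{-1}\int_0^{sT_k}c_k(t)\,dt\to0$ for each $s$. The variance of the time average in (ii) is
\[
2\int_0^1\frac1{T_k}\int_0^{sT_k}c_k(t)\,dt\,ds,
\]
which tends to zero by dominated convergence. Its mean tends to $\int\psi\,d\rho$ by \eqref{nelson}. This proves (ii). \qed

\begin{thebibliography}{99}
\bibitem{Bo} J.~Bochi, \emph{Genericity of zero Lyapunov exponents}, Ergodic Theory Dynam. Systems 22 (2002).
\bibitem{B} J.~Bourgain, \emph{Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. 176 (1996).
\bibitem{CFL} E.~Carlen, J.~Fr\"ohlich, J.~Lebowitz, \emph{Exponential relaxation to equilibrium for a one-dimensional focusing non-linear Schr\"odinger equation with noise}, arXiv:1409.2327.
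\bibitem{CXZ} Y.~Chen, S.~Xiang, Z.~Zhang, \emph{Exponential mixing for nonlinear Schr\"odinger equations perturbed by bounded degenerate noise}, arXiv:2604.05911.
\bibitem{DO} A.~Debussche, C.~Odasso, \emph{Ergodicity for the weakly damped stochastic non-linear Schr\"odinger equations}, arXiv:math/0410443.
\bibitem{DNY} Y.~Deng, A.~Nahmod, H.~Yue, \emph{Invariant Gibbs measures and global strong solutions for nonlinear Schr\"odinger equations in dimension two}, Ann. of Math. 200 (2024).
\bibitem{FFL} J.~Fritz, T.~Funaki, J.~Lebowitz, \emph{Stationary states of random Hamiltonian systems}, Probab. Theory Related Fields 99 (1994).
\bibitem{GV} G.~Gallavotti, E.~Verboven, \emph{On the classical KMS boundary condition}, Nuovo Cimento B 28 (1975).
\bibitem{HM} M.~Hairer, J.~Mattingly, \emph{Ergodicity of the 2D Navier-Stokes equations with degenerate stochastic forcing}, Ann. of Math. 164 (2006).
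\bibitem{K} A.~Katok, \emph{Ergodic perturbations of degenerate integrable Hamiltonian systems}, Math. USSR Izv. 7 (1973).
\bibitem{KNS} S.~Kuksin, V.~Nersesyan, A.~Shirikyan, \emph{Exponential mixing for a class of dissipative PDEs with bounded degenerate noise}, arXiv:1802.03250.
\bibitem{LMW} J.~Lebowitz, P.~Mounaix, W.-M.~Wang, \emph{Approach to equilibrium for the stochastic NLS}, Comm. Math. Phys. 321 (2013).
\bibitem{LRS} J.~Lebowitz, H.~Rose, E.~Speer, \emph{Statistical mechanics of the nonlinear Schr\"odinger equation}, J. Statist. Phys. 50 (1988).
\bibitem{MM} L.~Markus, K.~Meyer, \emph{Generic Hamiltonian dynamical systems are neither integrable nor ergodic}, Mem. Amer. Math. Soc. 144 (1974).
\bibitem{OT} T.~Oh, L.~Thomann, \emph{A pedestrian approach to the invariant Gibbs measures for the 2-$d$ defocusing nonlinear Schr\"odinger equations}, arXiv:1509.02093.
\bibitem{OU} J.~Oxtoby, S.~Ulam, \emph{Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. 42 (1941).
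\bibitem{RT} L.~Rey-Bellet, L.~Thomas, \emph{Low regularity solutions to a gently stochastic nonlinear wave equation in nonequilibrium statistical mechanics}, arXiv:math-ph/0312072.
\bibitem{WT} Y.~Wang, L.~Thomas, \emph{Stationary state solutions for a gently stochastic nonlinear wave equation with ultraviolet cutoffs}, arXiv:1005.1006.
\bibitem{Z} Y.~Zine, \emph{On the inviscid limit of the singular stochastic complex Ginzburg-Landau equation at statistical equilibrium}, arXiv:2212.00604.
\end{thebibliography}
\end{document}
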